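\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\size}{\mathrm{size}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\problem}[3]{\begin{center}\fbox{\begin{minipage}{0.92\linewidth}
\textsc{#1}\par\medskip\textbf{Input:} #2\par\smallskip\textbf{Question:} #3
\end{minipage}}\end{center}}

\title{Formula minimization is \(\Sigma_2^p\)-hard to approximate \\ within a polynomial factor, \\ and formula minimality is \(\Pi_2^p\)-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

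\begin{document}
\maketitle

\begin{abstract}
In the Minimum Equivalent Expression problem (MEE) one seeks a smallest propositional formula equivalent to a given one. Its decision version was proved \(\Sigma_2^p\)-complete under Turing reductions by Buchfuhrer and Umans, and under many-one reductions by Jaakkola. These results do not rule out good approximations. Nor do they classify the problem of recognizing minimal formulas, which led Meyer and Stockmeyer to define the polynomial hierarchy in 1972. We prove that, for every \(\eps>0\), MEE is \(\Sigma_2^p\)-hard to approximate within a factor of \(N^{1/3-\eps}\) on formulas of size \(N\). The exponent cannot be raised above \(2/3\) unless the hierarchy collapses. We also prove that recognizing minimal formulas is \(\Pi_2^p\)-complete. Both reductions are deterministic and many-one.
\end{abstract}

\section{Introduction}

Shortening a propositional formula without changing its meaning is one of the oldest computational tasks in logic. We measure a formula by its number of variable occurrences. The Minimum Equivalent Expression problem (MEE) is to decide whether a formula \(\phi\) has an equivalent of size at most a given number \(k\), and \textsc{Minimal} is the problem of deciding whether \(\phi\) has no smaller equivalent at all. Guessing a formula and testing equivalence places the first problem in \(\Sigma_2^p\) and the second in \(\Pi_2^p\).

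Meyer and Stockmeyer~\cite{MS72} used \textsc{Minimal} in 1972 to motivate the polynomial hierarchy, and MEE appears in the book of Garey and Johnson~\cite{GJ79}. Hemaspaandra and Wechsung~\cite{HW02} proved that \textsc{Minimal} is coNP-hard and that MEE is hard for parallel access to NP. Buchfuhrer and Umans~\cite{BU11} proved MEE \(\Sigma_2^p\)-complete under Turing reductions and raised the question of its approximability. Recently Jaakkola~\cite{Jaa26} obtained completeness under many-one reductions. These two reductions do not produce a growing gap. They also do not apply to \textsc{Minimal}, where the formula produced must be exactly optimal in the negative case. For DNF formulas more is known: minimization is \(\Sigma_2^p\)-complete~\cite{Uma01}, and it is \(\Sigma_2^p\)-hard to approximate within polynomial factors~\cite{Uma99,DU09}.

In this note we prove that MEE for unrestricted formulas is \(\Sigma_2^p\)-hard to approximate within \(N^{1/3-\eps}\), and that \textsc{Minimal} is \(\Pi_2^p\)-complete. As in the earlier work, we start from succinct set cover. To obtain a gap, we make every element of a cover pay for its own copy of the parity function. We then have to show that a formula cannot save by dividing the work among many copies. This lower bound is the main new ingredient. It combines Grigoriev's pseudo-expectation for Tseitin constraints~\cite{Gri01} with the approximating polynomials given by Reichardt's quantum algorithm~\cite{Rei11}. For \textsc{Minimal} we keep the construction of~\cite{BU11,Jaa26} and add a device that forces each of its leaves to be present in every optimal formula.

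Jaakkola's interest in MEE comes from explainable AI, where a smallest equivalent formula serves as an optimal faithful explanation of a classifier. In practice one would accept a nearly optimal explanation, and one would use a SAT solver to look for it. Our results show that, unless \(\Sigma_2^p=\mathrm{P}^{\mathrm{NP}}\), no polynomial-time algorithm with a SAT oracle can come within a factor of \(N^{1/3-\eps}\) of the optimum, or recognize an optimal explanation when it is given one.

\medskip

\noindent\textbf{Use of AI.} The proofs and the text of this note were produced by an AI system.

\section{Preliminaries}

Formulas are built from variables and the constants \(\top,\bot\) using \(\neg,\land,\lor\). The \textbf{size} of \(\phi\) is its number of variable occurrences, and \(L(\phi)\) is the least size of a formula equivalent to \(\phi\). The \textbf{depth} is the largest number of binary connectives on a path of the syntax tree. Moving negations to the variables changes neither measure, so we assume negation normal form and regard literals and constants as the leaves. A subformula always means a node of the syntax tree. We write \([n]=\{1,\dots,n\}\). When \(n\) is a power of two, the parity of \(n\) variables has a formula of size \(n^2\).

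\problem{Minimum Equivalent Expression (MEE)}{A formula \(\phi\) and an integer \(k\).}{Does \(L(\phi)\le k\) hold?}

\problem{Minimal}{A formula \(\phi\).}{Does \(L(\phi)=\size(\phi)\) hold?}

\noindent We call MEE \textbf{\(\Sigma_2^p\)-hard to approximate within \(g(N)\)} if every \(A\in\Sigma_2^p\) has a polynomial-time map to pairs \((\phi,k)\), \(k\ge1\), such that members of \(A\) give \(L(\phi)\le k\) and non-members give \(L(\phi)>g(\size(\phi))\cdot k\).

If \(w\) assigns positive integer weights to the variables, then \(\size_w\) counts each occurrence of \(p\) with weight \(w(p)\), and \(L_w\) is the corresponding minimum. Substituting for each variable \(p\) a conjunction of \(w(p)\) new variables turns \(\phi\) into a formula \(\phi^w\) of size \(\size_w(\phi)\). We use the following four known results.

\begin{lemma}[{\cite{BU11}; see \cite[Lemma 1]{Jaa26}}]\label{lem:weights}
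\(L(\phi^w)=L_w(\phi)\).
\end{lemma}

\begin{lemma}[\cite{BB94,BCE95}]\label{lem:balance}
For every \(\eps>0\) there is a constant \(C\) such that every formula of size \(s\) has an equivalent of size at most \(Cs^{1+\eps}\) and depth at most \(C\log(s+2)\).
\end{lemma}

\begin{lemma}[\cite{Rei11,BBCMW01}]\label{lem:degree}
Let \(f:\{0,1\}^t\to\{0,1\}\) have a formula of size \(t\), and let \(0<\xi\le1/3\). There is a multilinear real polynomial \(g\) of degree \(O(\sqrt t\log(1/\xi))\) such that \(0\le g\le1\) and \(|g-f|\le\xi\) on \(\{0,1\}^t\).
\end{lemma}

\noindent Here \(g\) is the acceptance probability of the \(O(\sqrt t)\)-query quantum algorithm for \(f\), after error reduction. The next lemma is a weak form of the expanders of Guruswami, Umans and Vadhan.

\begin{lemma}[\cite{GUV09}]\label{lem:guv}
For every \(\alpha>0\) there is a constant \(\kappa\) with the following property. For all \(\ell\ge2\) and \(2\le K\le2^\ell\), one can assign to each \(u\in\{0,1\}^\ell\), in time polynomial in \(\ell\), a set \(\Gamma(u)\) of at most \(\ell^\kappa\) positive integers not exceeding \(\ell^\kappa K^{1+\alpha}\), so that the sets assigned to any \(K\) distinct words have a union of size at least \(K/2\).
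\end{lemma}

\section{Main result}

Our first theorem concerns approximation.

\begin{theorem}\label{thm:gap}
For every \(\eps>0\), \(\mathrm{MEE}\) is \(\Sigma_2^p\)-hard to approximate within \(N^{1/3-\eps}\).
\end{theorem}

\noindent Fix \(A\in\Sigma_2^p\) and \(0<\eps<1/10\). We obtain the factor \(N^{1/3-3\eps}\), which suffices. The starting point is a gap version of succinct set cover. Such gaps, and the use of dispersers to create them, are due to Umans~\cite{Uma99}. We include a proof because we need a particular size bound.

Given a formula \(\theta\) in variables \(s_1,\dots,s_n\) and possibly others, call \(S\subseteq[n]\) \textbf{admissible} if \(\theta\) has a satisfying assignment in which \(S=\{i\mid s_i=1\}\).

\begin{lemma}\label{lem:gapcover}
From an input one can compute in polynomial time a power of two \(n\), larger than any prescribed constant, and a formula \(\theta\) of size \(O(n^{2+\eps})\) such that:
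\begin{enumerate}
\item if the input is in \(A\), then some \(I\subseteq[n]\) with \(|I|\le n^\eps\) meets every admissible set;
\item otherwise, every \(S\subseteq[n]\) with \(|S|\ge n-n^{1-\eps}\) is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate the input into a sentence \(\exists w\in\{0,1\}^h\,\forall z\,R(w,z)\). Let \(\ell\) be the least integer exceeding \(h\), the length of \(R\) and a large constant. Apply Lemma~\ref{lem:guv} with \(\alpha=\eps/2\) and \(K=\ell^\gamma\), and let \(n\) be the least power of two with \(n\ge\ell^\kappa K^{1+\alpha}\). The polynomials written \(\poly(\ell)\) below do not depend on the constant \(\gamma\). We take \(\gamma\) so large that they are at most \(n^\eps\) and that \(K/2>n^{1-\eps}\). Encode the words of length at most \(h\) injectively by words of length \(\ell\), so that each of them has a set \(\Gamma(u)\subseteq[n]\).

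Say that \(S\) misses \(u\) if \(S\cap\Gamma(u)=\emptyset\). A certificate for \(S\) consists of a set \(U\) of at most \(K\) words of length at most \(h\), together with a \(z\) falsifying \(R(u,z)\) for each \(u\in U\) of length \(h\). We require \(U\) to contain every missed word of length at most \(h\) that is empty or extends a member of \(U\) by one bit. There are at most \(2K+1\) words to test. For each of them we compute \(\Gamma\), look up \(\poly(\ell)\) of the bits \(s_i\), and compare the word with the members of \(U\). Thus certificates can be checked by a circuit of size \(n^2\poly(\ell)\). Introducing a variable for each gate gives a formula \(\theta\) of size \(O(n^{2+\eps})\) whose admissible sets are those with a certificate.

If \(\forall z\,R(w,z)\) holds, let \(I\) be the union of \(\Gamma(u)\) over the prefixes \(u\) of \(w\). Then \(|I|\le\poly(\ell)\le n^\eps\). A set disjoint from \(I\) misses all these prefixes, so a certificate for it would have \(w\in U\), which is impossible. If the sentence is false and \(n-|S|<K/2\), then \(S\) misses fewer than \(K\) words, and we can let \(U\) consist of all of them.
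\end{proof}

\subsection{The reduction}

Let \(n\) and \(\theta\) be given by Lemma~\ref{lem:gapcover}, and let \((V,E)\) be the hypercube graph on \(n\) vertices. For \(c\in\mathbb F_2^E\), define \(\partial c\in\mathbb F_2^V\) by letting \((\partial c)(z)\) be the sum of \(c\) over the edges at \(z\). The vector \(\partial c\) always has even weight.

For each \(i\in[n]\) we introduce a \textbf{block} of new variables, describing vectors \(x_i\in\mathbb F_2^V\) and \(c_i\in\mathbb F_2^E\). Writing \(S=\{i\mid s_i=1\}\), we want to enforce that
\begin{equation}\label{eq:link}
x_j=x_i+\partial c_i\qquad\text{whenever \(i<j\) are consecutive elements of \(S\).}
\end{equation}
Under this condition all \(x_i\) with \(i\in S\) have the same parity. The purpose of \(\partial c_i\) is that the parities of \(x_i\) and \(x_j\) on a proper subset of \(V\) differ by the sum of \(c_i\) over all edges leaving that subset. Intuitively, this makes work done on one copy expensive to combine with work done on another.

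Condition~\eqref{eq:link} has a small formula. Let \(J\subseteq[n]\) be a dyadic interval with \(|J|\ge2\), let \(z\in V\), and let \(b\) be a bit. Consider the statement that \(S\) meets the left half of \(J\) and that its last element \(i\) there satisfies \((x_i+\partial c_i)(z)=b\). Scanning the half from right to left expresses it as
\[
\bigl(s_i\land[(x_i+\partial c_i)(z)=b]\bigr)\lor(\neg s_i\land\cdots),
\]
which has size \(O(|J|\log^2n)\). In the same way we can state that \(S\) meets the right half and that its first element \(j\) there satisfies \(x_j(z)\ne b\). Let \(\lambda\) say that the two statements are never both true, for any \(J,z,b\). Any two consecutive elements of \(S\) lie in opposite halves of some \(J\), so \(\lambda\) expresses~\eqref{eq:link}. Its size is \(O(n^2\log^3n)\).

Let \(\pi_i\) be a formula of size \(n^2\) for the parity of \(x_i\). The reduction outputs
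\[
\phi:=\theta\land\lambda\land\bigvee_{i=1}^n(s_i\land\pi_i),
\qquad
k:=\size(\theta\land\lambda)+\lfloor n^\eps\rfloor(n^2+1).
\]
Thus \(N:=\size(\phi)=\Theta(n^3)\) and \(k=O(n^{2+\eps})\).

\subsection{Left to right direction}

Assume that the input is in \(A\), and take \(I\) from Lemma~\ref{lem:gapcover}. Whenever \(\theta\land\lambda\) is true, the set \(S\) meets \(I\), and all \(\pi_i\) with \(i\in S\) have the same value. Hence the disjunction in \(\phi\) can be restricted to \(i\in I\), which gives \(L(\phi)\le k\).

\subsection{Right to left direction}

This direction rests on the following lower bound, which is proved in Section~\ref{sec:chain}.

\begin{lemma}\label{lem:chain}
Fix a constant \(C\), let \(n\) be a sufficiently large power of two, and let \(1\le r\le n\). Let \(\psi\) be a formula of depth at most \(C\log n\) in the variables of \(x_1,\dots,x_r\) and \(c_1,\dots,c_{r-1}\). Suppose that \(\psi\) equals the parity of \(x_1\) whenever \(x_{j+1}=x_j+\partial c_j\) for all \(j<r\). Then the variables of some single block occur at least \(n^{2-\eps}\) times in \(\psi\).
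\end{lemma}

Assume that the input is not in \(A\). By Lemma~\ref{lem:balance}, \(\phi\) has an equivalent \(\psi\) of size \(O(L(\phi)^{1+\eps})\) and depth \(O(\log n)\). Suppose that \(\size(\psi)<n^{3-2\eps}\), and let \(S\) be the set of blocks with fewer than \(n^{2-\eps}\) occurrences in \(\psi\). Then \(|S|\ge n-n^{1-\eps}\), so \(S\) is admissible. Fix the variables of \(\theta\) to a satisfying assignment that witnesses this. Set to zero all blocks outside \(S\), and also \(c_{\max S}\). After renumbering the blocks in \(S\), the resulting formula contradicts Lemma~\ref{lem:chain}.

Therefore \(\size(\psi)\ge n^{3-2\eps}\), and \(L(\phi)=\Omega(n^{3-5\eps})\). It follows that \(L(\phi)/k=\Omega(n^{1-6\eps})\), which exceeds \(N^{1/3-3\eps}\) for large \(n\). This proves Theorem~\ref{thm:gap}, given Lemma~\ref{lem:chain}.

\subsection{The lower bound}\label{sec:chain}

The plan is to change the parities of \(x_1,\dots,x_r\) one at a time. At the intermediate stages one equation \(\partial c_j=x_j+x_{j+1}\) has no solution, and a formula can detect this. We therefore replace the missing solution by a pseudo-expectation, and \(\psi\) by a polynomial of low degree. Each step needs its own polynomial, so the main task is to show that two such polynomials receive almost the same value.

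Assume for a contradiction that every block has fewer than \(n^{2-\eps}\) occurrences in \(\psi\). Put \(H:=C\log n\) and \(D:=n/8\). By a function we mean a real-valued function of the variables, and we identify a formula with its truth value. For a set \(\Lambda\) of variables, \(\deg_\Lambda p\) is the degree of the multilinear representation of \(p\) in the variables of \(\Lambda\); the other variables are not counted. A \textbf{pseudo-expectation for \(\Lambda\)} is a linear functional \(\pE\) on the functions with \(\deg_\Lambda\le2D\) such that \(\pE[1]=1\) and \(\pE[q^2]\ge0\) whenever \(\deg_\Lambda q\le D\).

For \(1\le j\le r\), let \(\Lambda_j\) consist of the variables of \(c_{j-1},x_j,c_j\), where \(c_0\) and \(c_r\) are omitted. Put \(\Lambda_0=\Lambda_{r+1}=\emptyset\). Each \(\Lambda_j\) has fewer than \(2n^{2-\eps}\) occurrences in \(\psi\).

\begin{claim}\label{cl:hybrid}
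There are pseudo-expectations \(\pE_j\) for \(\Lambda_j\cap\Lambda_{j+1}\), where \(0\le j\le r\), such that \(\pE_0[\psi]=1\), \(\pE_r[\psi]=0\), and
\[
\pE_{j-1}[p]=\pE_j[p]\qquad\text{whenever \(1\le j\le r\) and \(\deg_{\Lambda_j}p\le D\).}
\]
\end{claim}

\begin{proof}
We first recall the functional of Grigoriev~\cite{Gri01} (see also~\cite{Sch08}). Write \(c(U)\) for the sum of the coordinates of a vector \(c\) in a set \(U\). Let \(\cut(T)\) be the set of edges leaving \(T\subseteq V\). The hypercube satisfies \(|\cut(T)|\ge\min(|T|,n-|T|)\), and a cut determines \(T\) up to complement. Hence every cut \(U\) with \(|U|\le2D\) equals \(\cut(T_U)\) for a unique set \(T_U\) with \(|T_U|\le|U|\). For \(a\in\mathbb F_2^V\), define a linear functional \(F_a\) on the functions of \(c\in\mathbb F_2^E\) of degree at most \(2D\) by
\[
F_a\bigl[(-1)^{c(U)}\bigr]:=
\begin{cases}
(-1)^{a(T_U)}&\text{if \(U\) is a cut},\\
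0&\text{otherwise}.
\end{cases}
\]
If \(a\) has even weight, then \(F_a\) is the average over the solutions of \(\partial c=a\). Indeed, the solutions form a coset of the cycle space, the vectors orthogonal to that space are the cuts, and \(c(\cut(T))=(\partial c)(T)\).

For every \(a\), the functional \(F_a\) is nonnegative on squares. To see this, call two edge sets of size at most \(D\) equivalent if their symmetric difference is a cut, and pick a representative \(U_0\) of each class. For \(U,U'\) in the class of \(U_0\), the set \(T_{U\triangle U_0}\triangle T_{U'\triangle U_0}\) has cut \(U\triangle U'\) and at most \(n/2\) elements. It must be \(T_{U\triangle U'}\), whose complement has at least \(3n/4\) elements. So for \(q=\sum_{|U|\le D}q_U(-1)^{c(U)}\) we get
\[
F_a[q^2]=\sum_{U_0}\Bigl(\,\sum_{U\text{ equivalent to }U_0}q_U(-1)^{a(T_{U\triangle U_0})}\Bigr)^2\ge0.
\]

Now define \(\pE_j\) as follows. Independently and uniformly, choose \(x_1,\dots,x_j\) of even weight and \(x_{j+1},\dots,x_r\) of odd weight. For each \(i\ne j\), choose \(c_i\) uniformly among the solutions of \(\partial c_i=x_i+x_{i+1}\). If \(0<j<r\), apply \(F_{x_j+x_{j+1}}\) to the remaining function of \(c_j\). Finally, average over the choices. This is a pseudo-expectation for \(\Lambda_j\cap\Lambda_{j+1}\). For \(j=0\) and \(j=r\) it is a true expectation over assignments satisfying all the equations, so \(\pE_0[\psi]=1\) and \(\pE_r[\psi]=0\).

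The variables outside \(\Lambda_j\) have the same distribution under \(\pE_{j-1}\) and \(\pE_j\), so fix them. By linearity we may take \(p=(-1)^{c_{j-1}(U)+x_j(T)+c_j(U')}\) with \(|U|+|T|+|U'|\le D\). In both functionals, once \(x_j\) is chosen, the vectors \(c_{j-1}\) and \(c_j\) are eliminated by \(F_{x_{j-1}+x_j}\) and \(F_{x_j+x_{j+1}}\). In both cases this leaves the same constant multiple of some \((-1)^{x_j(T')}\) with \(|T'|\le D\). Since \(T'\ne V\), its average over even \(x_j\) equals its average over odd \(x_j\).
\end{proof}

Next we construct the polynomials. We cut the formula into pieces and compose approximations of the pieces, a device also used in~\cite{KKLMO20}. Put
\[
b:=n^{\eps/4},\qquad d:=n^{1-\eps/3},\qquad \Delta:=(bH+1)d=o(n),\qquad \xi:=2^{-\log^2n}.
\]
Let \(\Lambda\) be one of the sets \(\Lambda_j\). The \textbf{level} of a subformula \(v\) of \(\psi\) is the least \(\ell\ge0\) such that \(v\) has at most \(b^\ell\) occurrences of variables from \(\Lambda\). If \(m\) is the level of \(\psi\), then \(b^{m-1}<2n^{2-\eps}\), so \(m=O(1)\).

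We define a function \(P_v\) for each subformula \(v\). On level \(0\), let \(P_v\) be the truth value of \(v\). Suppose that \(v\) has level \(\ell\ge1\), and let \(u_1,\dots,u_t\) be its maximal subformulas of lower level. The minimal subformulas of \(v\) of level \(\ell\) are disjoint, so there are fewer than \(b\) of them. Hence \(v\) has at most \(bH\) subformulas of level \(\ell\), and \(t\le bH+1\). We have \(v=f_v(u_1,\dots,u_t)\) for a formula \(f_v\) of size \(t\). Let \(g_v\) approximate \(f_v\) within \(\xi\) as in Lemma~\ref{lem:degree}, and put
\[
P_v:=g_v(P_{u_1},\dots,P_{u_t}).
\]
By induction, \(\deg_\Lambda P_v\le O(\sqrt b\log^3n)^\ell\). On levels below \(m\) this is at most \(n^{1-\eps/2}\log^{O(1)}n\le d\). Consequently all the inputs \(P_{u_i}\) have \(\deg_\Lambda\le d\), and every \(P_v\) has \(\deg_\Lambda\le\Delta\).

The functions \(P_v\) are pointwise close to the truth values, but a pseudo-expectation need not respect pointwise bounds. We therefore work with norms that it does respect. For Claims~\ref{cl:calculus} and~\ref{cl:gates}, fix a pseudo-expectation \(\pE\) for some \(\Lambda'\subseteq\Lambda\), and let degree mean \(\deg_{\Lambda'}\), which is at most \(\deg_\Lambda\). On functions of degree at most \(D\), the quantity \(\|q\|:=\pE[q^2]^{1/2}\) is a seminorm, and the Cauchy--Schwarz inequality holds. When \(\deg p+e\le D\), we write
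\[
\|p\|_e\le M\qquad\text{if}\qquad\|pq\|\le M\|q\|\ \text{ for all \(q\) of degree at most \(e\).}
\]

\begin{claim}\label{cl:calculus}
Let \(p_1,\dots,p_t\) have degree at most \(d\) and satisfy \(\|p_i^2-p_i\|_e\le\zeta\), where \(2td\le e\le D-2d\) and \(t\zeta\le1/4\). Let \(g\) be a multilinear polynomial and \(G:=g(p_1,\dots,p_t)\).
\begin{enumerate}
\item[(a)] If \(|g|\le M\) on \(\{0,1\}^t\), then \(\|G\|_{e-td}\le2M\).
\item[(b)] If \(0\le g(1-g)\le\xi\) on \(\{0,1\}^t\), then \(\|G^2-G\|_{e-2td}\le2\xi+8t\zeta\).
\end{enumerate}
\end{claim}

\begin{proof}
Put \(\rho:=\sqrt{1+4\zeta}\), so that \(\rho^t\le\exp(1/2)<2\). Let \(p\) be one of the \(p_i\), and let \(X,Y\) have degree at most \(d'\le e-d\). We first show that
\begin{equation}\label{eq:mix}
\|X\|_{e-d'},\ \|Y\|_{e-d'}\le M\quad\Longrightarrow\quad\|pX+(1-p)Y\|_{e-d'-d}\le\rho M.
\end{equation}
For \(q\) of degree at most \(e-d'-d\), we have
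\[
\|(pX+(1-p)Y)q\|^2=\|X\cdot pq\|^2+\|Y\cdot(1-p)q\|^2+2\,\pE\bigl[Xq\cdot(p-p^2)Yq\bigr].
\]
The first two terms sum to at most
\[
M^2\bigl(\|pq\|^2+\|(1-p)q\|^2\bigr)=M^2\bigl(\|q\|^2+2\,\pE[q\cdot(p^2-p)q]\bigr)\le(1+2\zeta)M^2\|q\|^2.
\]
The third is at most \(2\zeta\|Xq\|\,\|Yq\|\le2\zeta M^2\|q\|^2\). This proves~\eqref{eq:mix}.

Write \(G=p_tX+(1-p_t)Y\), where \(X\) and \(Y\) come from setting the last argument of \(g\) to \(1\) and \(0\). Induction on \(t\) and~\eqref{eq:mix} give \(\|G\|_{e-td}\le\rho^tM\), which proves~(a). For~(b), use the identity
\[
G^2-G=p_t(X^2-X)+(1-p_t)(Y^2-Y)+(p_t^2-p_t)(X-Y)^2.
\]
Since \(0\le g\le1\) on the cube, part~(a) gives \(\|X-Y\|_{e-(t-1)d}\le2\). Applying this twice bounds the last term by \(4\zeta\) on functions of degree at most \(e-2td\). The first two terms are handled by~\eqref{eq:mix} with \(d'=2(t-1)d\). By induction, \(\|G^2-G\|_{e-2td}\le\rho^t(\xi+4t\zeta)\).
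\end{proof}

For a subformula \(v\) that is not a leaf, let \(G_v(y,y')\) be \(yy'\) if \(v\) is a conjunction and \(y+y'-yy'\) if it is a disjunction.

\begin{claim}\label{cl:gates}
Every subformula \(v\) satisfies \(\|P_v\|_\Delta\le2\) and \(\|1-P_v\|_\Delta\le2\). If \(v\) has children \(u,u'\), then \(\|P_v-G_v(P_u,P_{u'})\|\le6\xi\).
\end{claim}

\begin{proof}
Put \(e_\ell:=D-2(\ell+1)\Delta\), \(\zeta_0:=0\) and \(\zeta_\ell:=2\xi+8(bH+1)\zeta_{\ell-1}\). Since \(m=O(1)\) and \(\Delta=o(n)\), we have \(e_m\ge2\Delta\) and \(\zeta_m\le n^{O(1)}\xi=n^{-\omega(1)}\). We claim that \(\|P_v^2-P_v\|_{e_\ell}\le\zeta_\ell\) whenever \(v\) has level at most \(\ell\). On level \(0\) the function \(P_v\) is Boolean, so this is clear. The induction step is Claim~\ref{cl:calculus}(b) with \(e=e_{\ell-1}\) and \(\zeta=\zeta_{\ell-1}\).

On level \(0\) the last assertion of Claim~\ref{cl:gates} holds with error zero, and the first two follow from \(\|P_vq\|^2+\|(1-P_v)q\|^2=\|q\|^2\). Let \(v\) have level \(\ell\ge1\). Claim~\ref{cl:calculus}(a), applied to \(g_v\) and \(1-g_v\), gives the first two assertions. For the last, consider a child \(u\) of \(v\). If \(u\) has level \(\ell\), then \(g_u\) is a polynomial in some of the arguments of \(g_v\). Otherwise \(u\) is one of the \(u_i\), and in this proof we let \(g_u\) stand for the corresponding argument. The two children use disjoint sets of arguments, so \(g_v-G_v(g_u,g_{u'})\) is multilinear. Its absolute value on the cube is at most \(3\xi\), and Claim~\ref{cl:calculus}(a) applies once more.
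\end{proof}

We can now finish the proof of Lemma~\ref{lem:chain}. Fix \(0\le j\le r\), and let \(P_v\) and \(P'_v\) be the functions built from \(\Lambda_j\) and \(\Lambda_{j+1}\). Claim~\ref{cl:gates} applies to both families with \(\pE=\pE_j\). The families agree on leaves. If \(v\) has children \(u,u'\), then
\[
G_v(P_u,P_{u'})-G_v(P'_u,P'_{u'})=X\cdot(P_u-P'_u)+Y\cdot(P_{u'}-P'_{u'})
\]
for some \(X\in\{P_{u'},1-P_{u'}\}\) and \(Y\in\{P'_u,1-P'_u\}\). Hence
\[
\|P_v-P'_v\|\le12\xi+2\|P_u-P'_u\|+2\|P_{u'}-P'_{u'}\|,
\]
and at the root we obtain \(\|P_\psi-P'_\psi\|\le4^{H+1}\xi\).

Let \(Q_j\) be the function \(P_\psi\) built from \(\Lambda_j\). In particular, \(Q_0=Q_{r+1}=\psi\). By the last bound and Cauchy--Schwarz, \(|\pE_j[Q_j]-\pE_j[Q_{j+1}]|\le4^{H+1}\xi\) for \(0\le j\le r\). By Claim~\ref{cl:hybrid}, \(\pE_{j-1}[Q_j]=\pE_j[Q_j]\) for \(1\le j\le r\). Summing gives
\[
1=\pE_0[\psi]-\pE_r[\psi]\le(n+1)\,4^{H+1}\xi=n^{-\omega(1)},
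\]
a contradiction. \qed

\subsection{A limit on the exponent}

Unlike the factor for succinct set cover, the factor for MEE cannot be made nearly linear. The proof uses the anticheckers of Lipton and Young~\cite{LY94}; a related limit for a DNF problem appears in~\cite{DU09}. We do not know where between \(1/3\) and \(2/3\) the best exponent lies.

\begin{proposition}
If \(\mathrm{MEE}\) is \(\Sigma_2^p\)-hard to approximate within \(3N^{2/3}\), then \(\Sigma_2^p=\Pi_2^p\).
\end{proposition}

\begin{proof}
We may assume \(1\le k\le N\). For a large constant \(C\), consider the \(\Sigma_2^p\) statement that there is a list of \(Ck^3\) assignments on which no formula of size at most \(k\) agrees everywhere with \(\phi\). It is false when \(L(\phi)\le k\). It suffices to show that it is true when \(L(\phi)>3N^{2/3}k\).

Suppose it is false. Then \(\phi\) depends on at most \(k\) variables, since \(2k+2\) assignments could witness the opposite. Set the other variables to zero and put \(a:=k+2\). Formulas of size at most \(k\) now compute \(2^{O(k^2)}\) functions. Under every distribution on assignments, one of them errs with probability at most \(1/(2a)\), for otherwise a random list would refute them all. By the minimax theorem, some distribution on these formulas errs with probability at most \(1/(2a)\) on every assignment. Take a conjunction of \(a\) disjunctions, each of \(a\) independent samples. It errs on a given assignment with probability at most \(\max\{2^{-a},a(2a)^{-a}\}<2^{-k}\), so some outcome is equivalent to \(\phi\). Thus \(L(\phi)\le9k^3\). Together with \(L(\phi)\le N\), this gives \(L(\phi)\le(9k^3)^{1/3}N^{2/3}\le3N^{2/3}k\).
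\end{proof}

\section{Minimal formulas}

Our second theorem classifies the problem of Meyer and Stockmeyer.

\begin{theorem}\label{thm:minimal}
\textsc{Minimal} is \(\Pi_2^p\)-complete under polynomial-time many-one reductions.
\end{theorem}

\noindent Membership was noted in the introduction. For hardness, fix \(A\in\Sigma_2^p\). We need set cover instances that come with a solution. A \textbf{term} is a conjunction of literals on distinct variables, and a \textbf{cover} for terms \(\theta_1,\dots,\theta_n\) is a set \(I\subseteq[n]\) with \(\bigvee_{i\in I}\theta_i\equiv\top\).

\begin{lemma}\label{lem:planted}
From an input one can compute in polynomial time terms \(\theta_1,\dots,\theta_n\), where \(n\ge3\) and each term has at least three literals, together with a cover \(I\), such that the input is in \(A\) if and only if there is a cover smaller than \(I\).
\end{lemma}

\begin{proof}
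Translate the input into a sentence \(\exists w\in\{0,1\}^h\,\forall z\,R(w,z)\) with \(R\) in DNF~\cite{Sto76} and \(h\ge3\). Replace the literals \(w_j\) and \(\neg w_j\) by \(\neg a_j\) and \(\neg b_j\) respectively, where \(a_j,b_j\) are new variables. Let \(d_1,\dots,d_m\) be the resulting terms. Introduce selector variables \(s_1,\dots,s_{m+h}\), and put \(\sigma_e:=\bigwedge_{f\ne e}\neg s_f\). Take the following terms:
\begin{enumerate}
\item \(s_e\land s_f\) for all \(e<f\);
\item for each \(e\le m\), the term \(\sigma_e\land d_e\) and the terms \(\sigma_e\land s_e\land\neg\lambda\), where \(\lambda\) is a literal of \(d_e\);
\item for each \(j\le h\), with \(e=m+j\), the \(a\)-pair \(\sigma_e\land a_j\), \(\sigma_e\land s_e\land\neg a_j\) and the \(b\)-pair \(\sigma_e\land b_j\), \(\sigma_e\land s_e\land\neg b_j\);
\item \(\bigwedge_e\neg s_e\).
\end{enumerate}
Let \(I\) contain all the terms except the \(b\)-pairs. It is a cover.

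Each term of type 1 or 2 is the only true term under some assignment, so it belongs to every cover. The assignments whose only true selector is \(s_{m+j}\) can be covered only by the four terms of type 3 for \(j\). At least two of them are needed, and two suffice only if they form one of the pairs. So a cover smaller than \(I\) must consist of the terms of types 1 and 2 and one pair for each \(j\).

Given such a choice, put \(w_j=1\) for an \(a\)-pair and \(w_j=0\) for a \(b\)-pair. The choice covers every assignment with a true selector. It covers the others exactly when \(\bigvee_ed_e\) holds whenever the chosen variables \(a_j\) or \(b_j\) are all false. These variables and their unchosen partners occur only negatively in the \(d_e\). So it suffices to consider the case where the partners are true, and then \(\bigvee_ed_e\) becomes \(R(w,z)\). Hence a smaller cover exists exactly when the sentence is true.

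All terms have at least two literals. Finally, replace every term \(\theta\) by \(\theta\land u\) and \(\theta\land\neg u\), for one new variable \(u\). This doubles both \(|I|\) and the least size of a cover.
\end{proof}

\subsection{The reduction}

Take \(\theta_1,\dots,\theta_n\) and \(I\) from Lemma~\ref{lem:planted}, and let \(B:=\sum_i\size(\theta_i)\). For each literal \(\lambda\) of each \(\theta_i\), introduce a new variable \(y_{i,\lambda}\), called a \textbf{tag}, and put
\[
\theta_i^+:=\bigwedge_{\lambda\in\theta_i}(\lambda\lor y_{i,\lambda}).
\]
We insert these formulas into the construction of~\cite{Jaa26}. With new variables \(p_1,\dots,p_n,q,r\), define, for \(J\subseteq[n]\),
\[
\eta:=\bigvee_{i=1}^n\neg p_i,\qquad
\delta:=\eta\land\bigvee_{i=1}^n(p_i\land\theta_i^+),\qquad
\phi_J:=\delta\lor\Bigl(r\land\Bigl(\neg q\lor\bigvee_{i\in J}\neg p_i\Bigr)\Bigr).
\]
Let \(w\) give weight \(M:=B+3n+1\) to the tags and to \(q,r\), and weight \(1\) to all other variables. Then
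\begin{equation}\label{eq:size}
\size_w(\phi_J)=(B+2)M+B+2n+|J|<(B+3)M.
\end{equation}
The idea is that an optimal formula can afford each tag only once, and that each tag then needs its own occurrence of its literal's variable next to it.

The reduction outputs \(\phi_I^w\). By Lemmas~\ref{lem:weights} and~\ref{lem:planted}, it remains to prove that a smaller cover exists if and only if \(L_w(\phi_I)<\size_w(\phi_I)\).

\subsection{Left to right direction}

Every cover \(J\) satisfies \(\phi_J\equiv\phi_{[n]}\). Indeed, the two formulas could differ only where \(\delta\) is false and \(\eta\) is true. There all \(p_i\land\theta_i^+\) are false. Some \(i\in J\) has \(\theta_i\) true, hence \(\theta_i^+\) true and \(p_i\) false, so the formulas agree. If there is a cover \(J\) with \(|J|<|I|\), then \(\phi_J\equiv\phi_I\), and \(\phi_J\) has smaller weighted size by~\eqref{eq:size}.

\subsection{Right to left direction}

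Assume that no cover is smaller than \(I\), and let \(\psi\equiv\phi_I\) have \(\size_w(\psi)\le\size_w(\phi_I)\). We show that equality holds.

Setting all \(p_i\) to \(1\) turns \(\phi_I\) into \(r\land\neg q\). Setting only \(p_i\) to \(1\) turns \(\delta\) into \(\theta_i^+\). So \(\delta\) depends on every tag, and \(\phi_I\) depends on all \(B+2\) variables of weight \(M\). By~\eqref{eq:size}, each of these occurs exactly once in \(\psi\), with \(r\) positive and \(q\) negative. The next claim and its proof are taken from~\cite{Jaa26}.

\begin{claim}\label{cl:split}
The leaves of \(\psi\) other than \(r\) can be divided between two formulas \(\alpha\) and \(\beta\) such that \(\alpha\equiv\delta\) and \(\delta\lor\beta\equiv\eta\lor\neg q\).
\end{claim}

\begin{proof}
Follow the path from \(r\) to the root. Let \(\alpha\) be the disjunction of the siblings met at \(\lor\)-gates, and \(\beta\) the conjunction of those met at \(\land\)-gates. If \(\delta\) and \(q\) are both false, then \(\psi\) equals \(r\), so \(\alpha\) is false. As \(q\) occurs only negatively, it follows that \(\alpha\models\delta\). Thus \(\psi\) is true when \(\alpha\) is true, and otherwise \(\psi\) equals \(r\land\beta\). Now compare \(\alpha\lor(r\land\beta)\) with \(\phi_{[n]}\) for \(r=0\) and for \(r=1\).
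\end{proof}

Since \(\alpha\equiv\delta\), each tag occurs in \(\alpha\), and it does so exactly once. For a tag \(y\), let \(T_y\) be the largest subformula of \(\alpha\) that contains \(y\) and no other tag. These \(B\) subformulas are pairwise disjoint.

\begin{claim}\label{cl:private}
If \(y=y_{i,\lambda}\), then \(T_y\) contains the variable of \(\lambda\).
\end{claim}

\begin{proof}
Suppose not. The sibling \(U\) of \(T_y\) contains a tag \(y'=y_{j,\mu}\), and we choose one with \(\mu\ne\lambda\) if possible. Set \(p_i\) and \(p_j\) to \(1\) and the other variables among \(p_1,\dots,p_n\) to \(0\). As \(n\ge3\), the formula \(\alpha\) now computes \(\theta_i^+\lor\theta_j^+\). Once the variables of the terms are fixed too, each of \(\theta_i^+,\theta_j^+\) is the conjunction of the tags of its false literals.

Consider first the case \(\mu\ne\lambda\). Choose an assignment \(v\) to the variables of the terms with \(\lambda\) true and \(\mu\) false. If \(i\ne j\), arrange also that each of \(\theta_i,\theta_j\) has a false literal on a variable other than that of \(\lambda\). To do so, falsify a literal of \(\theta_i\) on a variable different from those of \(\lambda\) and \(\mu\); if \(\mu=\neg\lambda\), also falsify a literal of \(\theta_j\) on yet another variable. This is possible because terms have at least three literals.

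Under \(v\), the formula \(\alpha\) depends on \(y'\) but not on \(y\). If we flip the variable of \(\lambda\), then \(\alpha\) depends on \(y\), and hence so does \(T_y\). The flip does not affect \(T_y\), so \(T_y\) depends on \(y\) under \(v\) as well. Because \(\alpha\) depends on \(y'\) under \(v\), the tags outside \(T_y\) and \(U\) can be set so that \(\alpha\) equals the parent of \(T_y\). For the same reason \(U\) is not constant, so its tags can be set so that this parent equals \(T_y\). Then \(\alpha\) depends on \(y\) under \(v\), a contradiction.

In the remaining case all tags in \(U\) belong to the literal \(\lambda\), and \(j\ne i\). Choose literals of \(\theta_i\) and \(\theta_j\) whose variables differ from each other and from that of \(\lambda\), and let \(y_1,y_2\) be their tags. Make these two literals and \(\lambda\) false, fix the other variables of the terms arbitrarily, and set all tags except \(y,y',y_1,y_2\) to \(1\). Now \(\alpha\) computes
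\[
(y\land y_1)\lor(y'\land y_2).
\]
The parent of \(T_y\) contains the only occurrences of \(y\) and \(y'\), and it contains neither \(y_1\) nor \(y_2\). So the four values of \((y,y')\) yield at most two different functions of \((y_1,y_2)\). The displayed formula yields four.
\end{proof}

It remains to count the leaves of weight \(1\). By Claim~\ref{cl:private}, \(\alpha\) has at least \(B\) occurrences of the variables of the terms. With all tags set to \(1\), the formula \(\delta\) says that \(p_1,\dots,p_n\) are not all equal. So \(\alpha\) also contains both \(p_i\) and \(\neg p_i\) for every \(i\), which gives \(2n\) more leaves.

Finally, as in~\cite{Jaa26}, the set \(J\) of all \(i\) such that \(p_i\) occurs in \(\beta\) is a cover. Otherwise \(J\ne[n]\), and some assignment falsifies every \(\theta_j\) with \(j\in J\). Extend it by setting the tags to \(0\), \(q\) to \(1\), and \(p_i\) to \(1\) exactly for \(i\in J\). Then \(\eta\) is true and \(\delta\) is false, so \(\beta\) is true by Claim~\ref{cl:split}. Raising the remaining \(p_i\) to \(1\) keeps \(\beta\) true but makes \(\eta\lor\neg q\) false, contrary to the same claim. Hence \(\beta\) has at least \(|J|\ge|I|\) leaves of weight \(1\). Altogether,
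\[
\size_w(\psi)\ge(B+2)M+B+2n+|I|=\size_w(\phi_I).
\]
This completes the proof of Theorem~\ref{thm:minimal}. \qed

\end{document}
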